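\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vt}{\vartheta}
\newcommand{\ve}{\varepsilon}
\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Exponential mixing and accessibility]{Exponential Mixing for Accessible Partially Hyperbolic Systems with Regular Stable Foliation}
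\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the rate of mixing of volume preserving partially hyperbolic systems whose center is nonlinear and of arbitrary dimension. We prove that accessibility implies exponential mixing in two settings. The first consists of dynamically coherent diffeomorphisms with a $C^{1+\beta}$ stable foliation and a $\beta$-bunched center. It contains open sets for every dimension of the center. The second consists of all center bunched non-invertible local diffeomorphisms without a strong stable direction. The proof bounds an averaging operator by its symbol, and shows that a system with trapped covectors at every point cannot be accessible.
\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the speed of mixing of volume preserving partially hyperbolic systems. Burns and Wilkinson \cite{BW} proved that an accessible, center bunched $C^2$ diffeomorphism has the K property, and hence is mixing. Their argument gives no rate. Obtaining one is a well known problem; see \cite{W} and the introduction of \cite{TZ2}.

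We show that accessibility forces an exponential rate for an open class of diffeomorphisms, whose main feature is that the stable foliation is better than $C^1$. For non-invertible maps without a strong stable direction, we obtain the same conclusion under center bunching alone. In both cases the center may have any dimension, and we assume neither genericity nor anything about the signs of the center exponents. The case of diffeomorphisms whose two strong foliations are both merely H\"older is not settled here.

The method comes from the work of Chen and Hu \cite{CH} on torus extensions of expanding maps, which builds on Faure \cite{F}. They bound an operator $Q$ at high frequency by the symbol of $Q^*Q$. This symbol is an average over inverse branches, and it is less than $1$ unless some covector stays trapped along every branch. Such a covector yields a closed one-form and then a coboundary. We follow the same plan. Stable leaves take the place of inverse branches, and the failure of accessibility takes the place of the coboundary.

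Exponential mixing has been derived from non-integrability mainly when the center is isometric. Dolgopyat treated Anosov flows with $C^1$ strong foliations \cite{D98} and compact group extensions of expanding maps \cite{D02}. Butterley and War \cite{BuW} treated Anosov flows with a $C^{1+}$ stable bundle, and Tsujii and Zhang \cite{TZ1} treated smooth three-dimensional Anosov flows. Our two settings are the nonlinear counterparts of those in \cite{BuW} and \cite{D02}.

For a nonlinear center, the results known to us need a further hypothesis. Examples are a sign condition on the center exponents \cite{D00}, a transversality or expansion condition on covectors at every point \cite{CL,T,CF}, and closeness to the time-one map of a generic three-dimensional flow \cite{TZ2}. DeWitt and Dolgopyat \cite{DD} use an averaged symbol for independent random diffeomorphisms.

Three points need new arguments. First, there is no Fourier decomposition along the center, and frequencies drift under iteration. We replace the uniform norm bound of \cite{CH} by a smoothing estimate and a renewal inequality. Second, we can exclude trapped covectors only on an open set, which some orbits may avoid forever. We show that such orbits are exponentially rare either along stable leaves or along unstable leaves, and that each kind of rarity gives a gain in $L^2$. Third, the span of the unstable directions is only H\"older, so its integrability has to come from holonomies instead of differential forms.

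The results are stated in Section~\ref{Sstate}, and Section~\ref{Sprelim} collects standard facts. Section~\ref{Sthm} deduces the theorems from Propositions~\ref{Psmooth} and~\ref{Pspan}, which are proved in Section~\ref{Sprop}. The key estimate, Lemma~\ref{Lkey}, occupies Section~\ref{Skey}.

\section{Statement of results.}\label{Sstate}

Let $M$ be a closed connected manifold with a smooth probability volume $m$. Let $F:M\to M$ be a $C^2$ local diffeomorphism with $F_*m=m$. Let $f:X\to X$ be its inverse limit, with projection $\pi:X\to M$, and write $m$ also for the invariant lift of $m$. If $F$ is invertible, then $X=M$ and $f=F$.

We assume that there is a continuous invariant splitting $\pi^*TM=E^s\oplus E^c\oplus E^u$ with $E^c,E^u\ne0$. We assume also that, for some continuous norm, the functions
\[
\nu=\|(Df|E^u)^{-1}\|,\qquad \gamma_+=\|Df|E^c\|,\qquad \gamma_-=\|(Df|E^c)^{-1}\|
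\]
satisfy $\nu<1$ and $\nu\gamma_+<1$. We consider two types of systems.
\begin{itemize}
\item[(D)] $F$ is a diffeomorphism, $E^s\neq0$, and $\|Df|E^s\|<\min\{1,1/\gamma_-\}$.
\item[(E)] $F$ is not invertible, and $E^s=0$.
\end{itemize}

Let $W^u(x)\subset X$ be the strong unstable leaf of $x$, and $W^u_1(x)$ its open unit ball about $x$. In type (D), define $W^s(x)$ and $W^s_1(x)$ likewise. In type (E), put $W^s_1(x)=\pi^{-1}(\pi x)$ and $W^s(x)=\bigcup_{j\ge0}f^{-j}W^s_1(f^jx)$.

\begin{definition}
The map $F$ is \emph{accessible} if any two points of $X$ are joined by a finite chain in which consecutive points lie in a common set $W^s_1$ or $W^u_1$. It is \emph{$\beta$-bunched}, where $0<\beta\le1$, if $\gamma_+\gamma_-\nu^\beta<1$ everywhere. It is \emph{exponentially mixing} if for each $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
\Big|\int\phi\cdot\varphi\circ F^n\,dm-\int\phi\,dm\int\varphi\,dm\Big|\le Ce^{-cn}\|\phi\|_{C^\alpha}\|\varphi\|_{C^\alpha}
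\]
for all $\phi,\varphi\in C^\alpha(M)$ and $n\ge0$.
\end{definition}

In type (E), accessibility means that any two points of $M$ are joined by finitely many arcs of unstable manifolds, with arbitrary choices of past. In that type $1$-bunching is the usual center bunching. In type (D), we call $F$ \emph{coherent} if $E^c\oplus E^u$ is tangent to an invariant foliation $W^{cu}$ subfoliated by $W^u$.

\begin{theoremmain}\label{ThmD}
Let $F$ be of type {\rm(D)}, coherent and $\beta$-bunched, and suppose that $W^s$ has foliation charts of class $C^{1+\beta}$. If $F$ is accessible, then it is exponentially mixing.
\end{theoremmain}

\begin{theoremmain}\label{ThmE}
Let $F$ be of type {\rm(E)} and center bunched. If $F$ is accessible, then it is exponentially mixing.
\end{theoremmain}

The hypotheses of Theorem~\ref{ThmD}, other than accessibility, hold on open sets.

\begin{cor}\label{Cor}
Let $A$ be a hyperbolic automorphism of $\TT^d$, $d\ge3$, with one-dimensional stable space. Let $h$ be a smooth volume preserving diffeomorphism of a closed connected manifold of positive dimension. If $q$ is large, then $A^q\times h$ has a $C^1$ neighborhood in which every accessible volume preserving $C^3$ diffeomorphism is exponentially mixing and Bernoulli. When $h$ is an isometry, one can take $q=1$.
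\end{cor}

\begin{remark}
Theorem~\ref{ThmE} applies to skew products $(z,v)\mapsto(Tz,h_z(v))$ over a smooth expanding map $T$. The fiber maps $h_z$ may be any diffeomorphisms that preserve Riemannian volume, provided that $\|Dh_z\|\,\|(Dh_z)^{-1}\|$ is less than the minimal expansion of $T$. The fiber maps in \cite{CH,D02} are translations of a compact group.
\end{remark}

Both theorems follow from a criterion that involves neither bunching nor coherence. Its standing hypothesis is the following.
\begin{itemize}
\item[(R)] Either $F$ is of type (D) and $W^s$ has $C^{1+\beta}$ charts, or $F$ is of type (E) and $\beta=1$.
\end{itemize}
Under (R), the derivative of the stable holonomy identifies the fibers of $\CN=\pi^*TM/E^s$ along each $W^s(x)$. In type (E) the stable holonomies are the branches of $F^{-j}\circ F^j$. Let $\CD(x)\subset\CN_x$ be the span of the images of all $E^u(x')$ with $x'\in W^s(x)$. We call $F$ \emph{spanning} if $\CD(x)=\CN_x$ for at least one $x$.

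\begin{theoremmain}\label{ThmS}
If $F$ satisfies {\rm(R)} and is accessible and spanning, then it is exponentially mixing.
\end{theoremmain}

\section{Invariant Laminations: Preliminaries}\label{Sprelim}

We assume (R) from now on, and put $k=\dim\CN_x$. Except in Subsection~\ref{SSspan}, vectors and covectors are measured in a smooth Riemannian metric. In type (E) we give $X$ the distance $\sum_{j\ge0}\varsigma^jd_M(\pi f^{-j}x,\pi f^{-j}x')$ with $\varsigma>0$ small. Then $f^{\pm1}$ are Lipschitz in both types. The constant $C$ may change from line to line.

\subsection{Boxes}

Cover $X$ by finitely many open \emph{boxes} $B\cong T\times Y$ with coordinates $x=(p,y)$. Here $T$ is a ball in $\RR^k$, and each \emph{plaque} $\{p\}\times Y$ lies in the set $W^s_1$ of each of its points. In type (D) the boxes are foliation charts. In type (E), $T$ is a coordinate ball of $M$ and $Y$ is the Cantor set of sequences of inverse branches over $T$. We take charts that extend beyond the closures of the boxes.

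The differential $dp$ identifies $\CN_x$ with $\RR^k$, and the linear holonomy along a plaque becomes the identity. Changes of coordinates, stable holonomies and $f^{\pm1}$ act on $p$ by $C^{1+\beta}$ maps. For $\xi\in\RR^k$, let $|\xi|^u_x$ be the norm of the restriction of the covector $\xi\cdot dp$ to $E^u(x)$.

In a box we write
\[
dm=dm_p(y)\,dp,\qquad Iw(p)=\int w(p,y)\,dm_p(y).
\]
In type (D), $m_p$ has a positive $\beta$-H\"older density. In type (E), it is a smooth positive multiple of the law of the Markov chain that moves from $z$ to $z'\in F^{-1}z$ with probability $1/J(z')$, where $J$ is the Jacobian of $F$ with respect to $m$. We write $\vol$ for Riemannian volume on leaves and, in type (E), for this law on $W^s_1$.

We have $Df\,\CD(x)=\CD(fx)$, and $f$ contracts stable sets. So if $F$ is spanning, there are a box and an open ball $T_0\subset T$ such that
\begin{equation}\label{span}
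\text{the spaces } dp(E^u(p,y)),\ y\in Y,\ \text{span }\RR^k\text{ for every }p\in T_0 .
\end{equation}

\subsection{Standard facts}

For the first two facts see \cite{HPS,PS,PSW,QXZ}.

\begin{itemize}
\item[(P1)] The bundle $E^u$ is $\theta$-H\"older for all small $\theta$. Fix any such $\theta\le\beta$, and let $\|\cdot\|_\theta$ be the H\"older norm on $X$. There is $\vt<1$ such that the oscillations of $\phi\circ f^n$ on each $W^s_1$, and of $\phi\circ f^{-n}$ on each $W^u_1$, are at most $C\vt^n\|\phi\|_\theta$.
\item[(P2)] The unstable leaves, and the stable leaves in type (D), are uniformly $C^2$ and vary continuously. The conditional measures of $m$ on them have densities whose logarithms are uniformly Lipschitz along leaves. The measure $m$ has full support.
\item[(P3)] There is $\theta'\in(0,\theta]$ such that $\|Iw\|_{C^{\theta'}(\RR^k)}\le C\|w\|_\theta$ for all $w$ compactly supported in a box.
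\end{itemize}
Fact (P3) is clear in type (D). In type (E), approximate $w$, with exponentially small error, by a function of $p$ and the first $n$ branches. The logarithms of the weights of these branches are Lipschitz in $p$ with constant $C^n$. Taking $n$ to be a small multiple of $-\log|p-p'|$ gives (P3).

\subsection{Some Theorems}

\begin{theorem}[Coud\`ene \cite{C}]\label{Tcoud}
Let $f$ be a homeomorphism of a compact metric space preserving a Borel probability measure, and let $\phi\in L^2$. Every weak limit point of $\phi\circ f^n$ is, off a null set, constant on stable sets and on unstable sets.
\end{theorem}

The next statement is the transitive case of the orbit theorem, in the $C^1$ form due to Stefan.

\begin{theorem}[Stefan \cite{S}]\label{Tstefan}
Consider a family of local flows on $M$, each of class $C^1$ jointly in time and space, which generate a transitive pseudogroup. Then each $T_zM$ is spanned by vectors $D\Psi(v(\Psi^{-1}z))$, where $v$ is the velocity field of one of the flows and $\Psi$ is a finite composition of time-$t$ maps of the flows.
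\end{theorem}

\section{Smoothing and Accessibility: Proof of the Theorems}\label{Sthm}

\subsection{Two propositions}

For integers $j\ge0$ put
\[
\CF_j=\Big\{\phi:\ \int\phi\,dm=0,\quad\|\phi\|_{L^2}\le1,\quad\|\phi\|_\theta\le2^{(k+1)j}\Big\}.
\]

\begin{prop}\label{Psmooth}
Let $F$ be accessible and spanning, and let $\chi\in C^\theta$ be compactly supported in a box. There are $C,\ve>0$ and an integer $K\ge1$ such that
\[
\Big|\int\phi\circ f^{-n}\cdot\chi\cdot\psi\circ p\,dm\Big|\le C\lambda^{-\ve}\|\psi\|_{L^2(\RR^k)}
\]
whenever $\phi\in\CF_j$, $n\ge Kj$, $\lambda\ge1$, and $\supp\widehat\psi\subset\{\lambda/2\le|\xi|\le2\lambda\}$.
\end{prop}

\begin{prop}\label{Pspan}
Let $F$ be accessible and $\beta$-bunched. In type {\rm(D)}, assume also that it is coherent. Then $F$ is spanning.
\end{prop}

\subsection{Proof of Theorem~\ref{ThmS}}

We first obtain mixing without a rate.

\begin{lemma}\label{Lmix}
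If $F$ is accessible and spanning, then $f$ is mixing.
\end{lemma}

\begin{proof}
By Theorem~\ref{Tcoud}, it suffices to show that a bounded function $u$ is constant if it is almost everywhere constant along stable and unstable sets. In the box of \eqref{span} we have $u=\tilde u\circ p$.

Let $e$ be the orthogonal projection to $E^u$ of a smooth vector field, and let $\chi$ be Lipschitz with compact support in the box. By (P2) we may integrate by parts along unstable leaves. This gives
\begin{equation}\label{parts}
\Big|\int\tilde u\;Z\cdot\nabla\zeta\,dp\Big|\le C\|\zeta\|_{L^1}\quad\text{for }\zeta\in C_c^\infty,
\qquad\text{where } Z=I(\chi\,dp(e)).
\end{equation}
The field $Z$ is $\theta'$-H\"older by (P3). By \eqref{span}, $k$ such fields form a basis on some open ball.

Put $\zeta_r(p)=r^{-k}\zeta(p/r)$. Apply \eqref{parts} to translates of $\zeta_r$ and freeze each field at the center of the translate. On a smaller ball this yields $|\nabla(\tilde u*\zeta_r)|\le C_\zeta r^{\theta'-1}$ for small $r$. Since $\partial_r\zeta_r=-\sum_i\partial_i[(p_i\zeta)_r]$, the same bound holds for $\partial_r(\tilde u*\zeta_r)$. Taking $\int\zeta=1$, we see that $\tilde u*\zeta_r$ converges uniformly there as $r\to0$.

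Let $U$ be the set of points near which $u$ agrees almost everywhere with a continuous function. We have shown that the open set $U$ is nonempty. If $W^s_1(x)$ or $W^u_1(x)$ meets $U$, then near $x$ the function $u$ equals its leafwise average against a cutoff supported in $U$. That average is continuous, so $x\in U$. Accessibility gives $U=X$. The continuous version of $u$ is constant on every leaf, and therefore constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmS}]
Let $\{\chi_i\}$ be a Lipschitz partition of unity subordinate to the boxes, whose coordinates and plaque integrals we denote by $p_i$ and $I_i$. Choose $\alpha_i\ge0$ in $C^\theta$, compactly supported in the $i$-th box, with $I_i\alpha_i=1$ on $p_i(\supp\chi_i)$. Define
\[
\CS u=\sum_i\alpha_i\cdot I_i(\chi_iu)\circ p_i .
\]
The adjoint $\CS^*w=\sum_i\chi_i\cdot I_i(\alpha_iw)\circ p_i$ is an average of $w$ over plaques. Hence $\CS$ preserves integrals, and by (P1)
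\begin{equation}\label{Sadj}
\|\CS^*(\varphi\circ f^n)-\varphi\circ f^n\|_\infty\le C\vt^n\|\varphi\|_\theta .
\end{equation}

Put
\[
\Delta_j(n)=\sup\Big\{\Big|\int\phi\cdot\varphi\circ f^n\,dm\Big|:\ \phi\in\CF_j,\ \|\varphi\|_\theta\le1\Big\}\le1 .
\]
By Lemma~\ref{Lmix} and the Arzel\`a--Ascoli theorem, $\Delta_j(n)\to0$ as $n\to\infty$ for each $j$.

Let $1=\sum_{l\ge0}\Pi_l$ be a Littlewood--Paley decomposition on $\RR^k$. For $\phi\in\CF_j$ and $n\ge Kj$, put $\psi_{il}=\Pi_lI_i(\chi_i\cdot\phi\circ f^{-n})$. We estimate $\psi_{il}$ by duality in two ways. Proposition~\ref{Psmooth} gives $\|\psi_{il}\|_{L^2}\le C2^{-\ve l}$. Bernstein's inequality gives $\|\chi_i\cdot(\Pi_l\psi)\circ p_i\|_\theta\le C2^{(k+1)l}\|\psi\|_{L^2}$, whence $\|\psi_{il}\|_{L^2}\le C2^{(k+1)l}\Delta_j(n)$.

Now $\CS(\phi\circ f^{-n})$ has mean zero and is the sum over $l$ of the functions $\sum_i\alpha_i\cdot\psi_{il}\circ p_i$. Subtract from each of them its mean and use Bernstein's inequality again. We obtain $\CS(\phi\circ f^{-n})=\sum_lc_l\phi_l$ with $\phi_l\in\CF_l$ and
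\[
c_l=C\min\{2^{-\ve l},\,2^{(k+1)l}\Delta_j(n)\}.
\]
Together with \eqref{Sadj}, this gives the renewal inequality
\begin{equation}\label{renew}
\Delta_j(n+n')\le\sum_{l\ge0}c_l\,\Delta_l(n')+C\vt^{n'}\qquad(n\ge Kj,\ n'\ge0).
\end{equation}

Take $n=Kj$ in \eqref{renew} and use $c_l\le C2^{-\ve l}$. Dominated convergence shows that $\sup_j\Delta_j(Kj+n')\to0$ as $n'\to\infty$. We can therefore fix $n_0$ such that, for every $j$, the coefficients belonging to $n=Kj+n_0$ satisfy $\sum_lc_l2^{\ve l/2}\le1/4$.

Choose $c>0$ with $e^{cK}\le2^{\ve/2}$, $e^{cn_0}\le2$ and $e^c\vt\le1$. The number
\[
\Lambda(N)=\sup_{j\ge0,\ n\le N}e^{c(n-Kj)}\Delta_j(n)
\]
is finite. The terms with $n<Kj+n_0$ are at most $2$. By \eqref{renew}, the other terms are at most $\Lambda(N)/2+2C$. So $\Lambda(N)$ is bounded independently of $N$, and $\Delta_0(n)\le Ce^{-cn}$. Since $\theta$ may be taken arbitrarily small, the theorem follows.
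\end{proof}

\subsection{Proof of Theorems~\ref{ThmD} and~\ref{ThmE}, and of Corollary~\ref{Cor}}

The two theorems follow from Proposition~\ref{Pspan} and Theorem~\ref{ThmS}.

For the corollary, let $\lambda_s$ be the contracting eigenvalue of $A$ and let $\lambda_+$ be the spectral radius. Since $|\det A|=1$ and there are at least two expanding eigenvalues, $|\lambda_s|\lambda_+^{1+\beta}<1$ for some $\beta\in(0,1)$. For $q$ large, or for $q=1$ if $h$ is an isometry, $A^q\times h$ is of type (D) and satisfies, in an adapted norm,
\[
\gamma_+\gamma_-\nu^\beta<1,\qquad\|Df|E^s\|\,\gamma_-\,\|Df\|^{1+\beta}<1 .
\]
Both inequalities are $C^1$ open. For a $C^3$ map the second one makes $E^s$, and hence $W^s$, of class $C^{1+\beta}$, by the $C^r$ section theorem \cite{HPS}. The center foliation of $A^q\times h$ is smooth, so coherence persists under $C^1$ perturbation \cite[\S7]{HPS}. Thus Theorem~\ref{ThmD} applies. Finally, an exponentially mixing $C^2$ diffeomorphism that preserves a smooth measure is Bernoulli \cite{DKR}. \qed

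\section{Symbols and Holonomies: Proof of Propositions~\ref{Psmooth} and~\ref{Pspan}}\label{Sprop}

\subsection{Proof of Proposition~\ref{Psmooth}}

Write $v=\phi\circ f^{-n}$ and $w=\chi\cdot\psi\circ p$. We may assume that $\|\psi\|_{L^2}=1$ and that $\lambda$ is large.

Since $j\le n$, we have $\|\chi v\|_\theta\le Ce^{C_1n}$ for some $C_1$. By (P3),
\[
\Big|\int vw\,dm\Big|=\Big|\int I(\chi v)\,\psi\,dp\Big|\le Ce^{C_1n}\lambda^{-\theta'}.
\]
This suffices when $\lambda\ge e^{2C_1n/\theta'}$, so assume the opposite inequality.

Let $c$, $L$ and $\Omega=\Omega_N$ be given by Lemma~\ref{Lkey}, where
\[
N=\lfloor\ve_0\log\lambda\rfloor,\qquad R=e^{2(L+1)N},\qquad\rho=R/\lambda .
\]
We fix $\ve_0>0$ so small that $N\le n/2$ and
\begin{equation}\label{small}
e^{LN}R^{k+2}\rho^{\theta'}\le\lambda^{-\theta'/2}.
\end{equation}
If $K$ is large, (P1) shows that both $v$ and $v\circ f^N$ oscillate by at most $C\vt^{n/4}\le C\vt^{N/2}$ on each $W^u_1$.

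\smallskip
\emph{Step 1: averaging along unstable leaves.}
Let $d_u=\dim E^u$. Choose a smooth even function $\omega\ge0$, supported in $[-1,1]$, with $\int_{\RR^{d_u}}\omega(|t|)\,dt=1$. Define
\[
\CU w(x)=\rho^{-d_u}\int_{W^u(x)}\omega\big(d_{W^u}(x,x')/\rho\big)\,w(x')\,d\vol(x').
\]
By (P2), $\CU$ is uniformly bounded on $L^2(m)$. Its adjoint has the same kernel up to a factor $1+O(\rho)$, and $\CU^*1=1+O(\rho)$. Hence $\|\CU^*v-v\|_{L^2}\le C(\rho+\vt^{N/2})$, and
\begin{equation}\label{split}
\Big|\int vw\,dm\Big|\le C(\rho+\vt^{N/2})+C\|(1-\Omega)v\|_{L^2}+\|\Omega\,\CU w\|_{L^2}.
\end{equation}

On an unstable plaque, the supremum of $|v\circ f^N|^2$ is at most $C$ times its mean plus $C\vt^N$. Lemma~\ref{Lkey}(1) and (P2) therefore give
\begin{equation}\label{ubad}
\|(1-\Omega)v\|_{L^2}^2\le\int(1-\Omega)\circ f^N\,|v\circ f^N|^2\,dm\le Ce^{-cN}.
\end{equation}

\smallskip
\emph{Step 2: freezing the coefficients.}
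For $x$ in the box, define a convolution operator on $\RR^k$ by
\[
M_x\psi(p)=\int_{E^u(x)}\omega(|t|)\,\psi\big(p+\rho\,dp_x(t)\big)\,dt .
\]
Its symbol is a function $\widehat\omega(\rho|\xi|^u_x)$ with $|\widehat\omega(s)|\le\min\{1,C/s\}$.

Tile $\RR^k$ by cubes $Q$ with centers $p_Q$ and side $C_0\rho$, where $C_0$ is a large constant. Put $s_Q=\sup_{5Q}(|\psi|+\lambda^{-1}|\nabla\psi|)$. The Plancherel--P\'olya inequality for band-limited functions gives $\sum_Q|Q|s_Q^2\le CR^k$.

Let $x=(p,y)$ with $p\in Q$, and write the unstable leaf near $x$ as a graph over $E^u(x)$. At parameter $\rho t$, with $|t|\le 2$, its $p$-coordinate is $p+\rho\,dp_x(t)+O(\rho^{1+\beta})$. Consequently
\[
\CU w(x)=\chi(x)\,M_x\psi(p)+O(R\rho^\theta s_Q).
\]
For fixed $p\in Q$, the function $x'\mapsto|\Omega(x')\chi(x')M_{x'}\psi(p)|^2$ has $\theta$-H\"older norm at most $Ce^{LN}Rs_Q^2$. By (P3), its integrals over the plaques of $p$ and of $p_Q$ differ by $O(e^{LN}R\rho^{\theta'}s_Q^2)$. Summing these errors and using \eqref{small}, we get
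\[
\|\Omega\,\CU w\|_{L^2}^2\le2\sum_Q\int|\Omega\chi|^2(p_Q,y)\int_Q|M_{(p_Q,y)}\psi|^2\,dp\,dm_{p_Q}(y)+C\lambda^{-\theta'/2}.
\]

\smallskip
\emph{Step 3: the symbol.}
Take a smooth function $0\le\zeta_Q\le1$, equal to $1$ on $3Q$ and supported in $5Q$, with $|\nabla\zeta_Q|\le C/\rho$. On $Q$ we have $M_x\psi=M_x(\zeta_Q\psi)$. Plancherel's theorem gives
\begin{equation}\label{planch}
\|\Omega\,\CU w\|_{L^2}^2\le C\sum_Q\int\sigma(p_Q,\xi)\,|\widehat{\zeta_Q\psi}(\xi)|^2\,d\xi+C\lambda^{-\theta'/2},
\end{equation}
where
\[
\sigma(p,\xi)=\int|\Omega\chi|^2(p,y)\,\big|\widehat\omega\big(\rho|\xi|^u_{(p,y)}\big)\big|^2\,dm_p(y)\le C .
\]
This average over a plaque plays the role of the sum over inverse branches in \cite{CH}.

Suppose that $|\xi|\ge\lambda R^{-1/2}$. At points where $|\xi|^u_x\ge e^{-LN}|\xi|$, we have $\rho|\xi|^u_x\ge R^{1/2}e^{-LN}=e^N$. The other points are controlled by Lemma~\ref{Lkey}(2). Hence $\sigma(p,\xi)\le C(e^{-2N}+e^{-cN})$.

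For the remaining frequencies, write $\psi=\operatorname{div}\Psi$ with $\|\Psi\|_{L^2}\le C/\lambda$. Then $\zeta_Q\psi=\operatorname{div}(\zeta_Q\Psi)-\nabla\zeta_Q\cdot\Psi$, and so
\[
\sum_Q\int_{|\xi|\le\lambda R^{-1/2}}|\widehat{\zeta_Q\psi}|^2\,d\xi\le C(\lambda R^{-1/2}+\rho^{-1})^2\lambda^{-2}\le C/R .
\]
Since $\sum_Q\|\zeta_Q\psi\|_{L^2}^2\le C$, the right side of \eqref{planch} is bounded by a constant times a negative power of $\lambda$. With \eqref{split} and \eqref{ubad}, this proves the proposition. \qed

\subsection{Proof of Proposition~\ref{Pspan}}\label{SSspan}

A \emph{$cu$-plaque} is a small piece of a leaf of $W^{cu}$ in type (D), and a set $T\times\{y\}$ in type (E). It is parametrized by $p$, and all computations in it use that coordinate. We give $\CN\cong E^c\oplus E^u$ the maximum of the norms from Section~\ref{Sstate}.

Enlarge $\nu$ and $\gamma_\pm$ slightly, keeping all strict inequalities, so that they also bound the rates at nearby points. Write $x_j=f^{-j}x$. Let $\nu_j$, $\mu_j$ and $\Gamma_j$ be the products of $\nu$, $\gamma_-$ and $\gamma_+$ over $x_1,\dots,x_j$.

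From $\nu\gamma_+<1\le\gamma_+\gamma_-$ we get $\nu<\gamma_-$. So $f^{-j}$ expands distances near $x$ in a $cu$-plaque by at most $C\mu_j$, as long as they stay small. Moreover, there is $\tau<1$ such that, for $i\le j$,
\begin{equation}\label{rates}
\nu_j\le\tau^j,\qquad\frac{\nu_j}{\mu_j}\le\tau^{j-i}\frac{\nu_i}{\mu_i},\qquad\Gamma_j\nu_j\mu_j^\beta\le\Gamma_j\mu_j\nu_j^\beta\le\tau^j .
\end{equation}

Steps 1 and 2 adapt known arguments \cite{PSW,ASV}. We include them because we need a formula for the derivative of the holonomy in charts that are only $C^{1+\beta}$.

\smallskip
\emph{Step 1: $E^u$ is uniformly $\beta$-H\"older on $cu$-plaques.}
Let $z$ lie in the $cu$-plaque of $x$, at a small distance $t$. Let $n$ be the first time at which $t\mu_n$ exceeds a fixed small constant, or $n=\infty$ if there is none. For $j\le n$, write $E^u(z_j)$ as the graph of a small linear map $P_j:E^u(x_j)\to E^c(x_j)$. Invariance gives
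\[
\|P_{j-1}\|\le(\gamma_+\nu)(x_j)\,\|P_j\|+C(t\mu_j)^\beta .
\]
If $n$ is finite, then $\|P_n\|\le C(t\mu_n)^\beta$. If $n=\infty$, then $\Gamma_j\nu_j\|P_j\|\to0$. In both cases \eqref{rates} yields $\|P_0\|\le Ct^\beta\sum_j\Gamma_j\nu_j\mu_j^\beta\le Ct^\beta$.

\smallskip
\emph{Step 2: the unstable holonomy.}
Let $A$ be the cocycle induced by $Df$ on $\CC=\CN/E^u$, and let $[\,\cdot\,]$ denote the projection to $\CC$. For nearby points $x,x'$ of a $cu$-plaque, identify $\CC_x$ with $\CC_{x'}$ through the common complement $E^c(x)$ in the chart. Call this identification $\iota$. By Step 1, $A$ is $\beta$-H\"older with respect to these identifications.

For $x'\in W^u(x)$ close to $x$, put $H^n=A^n(x'_n)\,\iota\,A^n(x_n)^{-1}$. Then $\|H^{n+1}-H^n\|\le C\Gamma_n\mu_n\nu_n^\beta\,d(x,x')^\beta$. By \eqref{rates}, the limit $H_{x,x'}$ exists and is independent of the charts used. It is continuous in $(x,x')$, commutes with $A$, and satisfies
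\begin{equation}\label{hol}
\|H_{x,x'}-\iota\|\le Cd(x,x')^\beta .
\end{equation}

Let $z,z'$ be points of the same $cu$-plaque that lie on one local unstable leaf, and put $t=\max\{|z-x|,|z'-x'|\}$. We claim that
\begin{equation}\label{deriv}
[z'-x']=H_{x,x'}[z-x]+o(t)\qquad\text{as }t\to0 .
\end{equation}
Choose $n$ such that $t\mu_n$ is comparable to $\nu_n$. Then $n\to\infty$ as $t\to0$, and $t\mu_j\le C\nu_j\tau^{n-j}$ for $j\le n$. Linearizing $f$ at time $-j$ costs $O((t\mu_j)^{1+\beta})$, and in $\CC$ this error is multiplied by at most $C\Gamma_j$ on its way to time $0$. By \eqref{rates},
\[
\sum_{j\le n}\Gamma_j(t\mu_j)^{1+\beta}\le Ct\,n\,\tau^{\beta n}=o(t).
\]
Thus $[z-x]=A^n(x_n)[z_n-x_n]+o(t)$, and likewise for the primed points.

At time $-n$, the unstable arcs from $x_n$ to $x'_n$ and from $z_n$ to $z'_n$ have length $O(\nu_n)$ and lie within $O(\nu_n)$ of $x_n$. By Step 1,
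\[
[z'_n-x'_n]=\iota[z_n-x_n]+O(\nu_n^{1+\beta}).
\]
At time $0$ the last error becomes $O(\Gamma_n\nu_n^{1+\beta})=O(t\,\Gamma_n\mu_n\nu_n^\beta)=o(t)$. This proves \eqref{deriv}.

Apply \eqref{deriv} with $z$ and $z'$ on flat transversals through $x$ and $x'$. It shows first that $|z-x|$ and $|z'-x'|$ are comparable, and then that the holonomy is differentiable with derivative $H_{x,x'}$. Since $H$ and $E^u$ are continuous, $W^u$ is a $C^1$ foliation of each $cu$-plaque.

\smallskip
\emph{Step 3: invariance of $\CD$.}
Let $G$ be the set where $\dim\CD$ is maximal. It is invariant and is a union of stable sets. Near a point of $G$, finitely many of the fields from Step 1, carried by stable holonomies, are independent and span $\CD$. Hence $G$ is open, and on $G$ the bundle $\CD$ is locally a $\beta$-H\"older function of $p$.

Backward recurrent points are dense, and the unstable leaf of such a point of $G$ lies in $G$. So $\overline G$ is a union of stable sets and also of unstable leaves. Accessibility gives $\overline G=X$.

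We claim that, for nearby $x,x'\in G$ on one local unstable leaf,
\begin{equation}\label{inv}
H_{x,x'}[\CD(x)]=[\CD(x')].
\end{equation}
By continuity we may assume that $x$ is backward recurrent. Consider times $n$ along which $x_n\to x$. By \eqref{hol} and the H\"older continuity of $\CD$ near $x$, the angle between $H_{x_n,x'_n}[\CD(x_n)]$ and $[\CD(x'_n)]$ is $O(\nu_n^\beta)$. Applying $A^n(x'_n)$ multiplies angles by at most $C\Gamma_n\mu_n$. The resulting bound tends to $0$ by \eqref{rates}, which proves \eqref{inv}.

\smallskip
\emph{Step 4: the orbit theorem.}
The set $G$ and the bundle $\CD$ descend to $M$. Let $\widetilde\CD\subset TM$ be the preimage of $\CD$ under the quotient by $E^s$.

For each $cu$-plaque, take the coordinate translations $\Phi_t$ along the leaves in small $C^1$ foliation charts of $W^u$, viewed as local flows in the variable $p$. In type (E) these are local flows on $M$. In type (D), extend them by $(p,y)\mapsto(\Phi_t(p),y)$, and add the coordinate translations in $y$. All these flows are $C^1$, and their velocities lie in $\widetilde\CD$. By \eqref{deriv} and \eqref{inv}, their time-$t$ maps preserve $\widetilde\CD$ at points where both source and image lie in $\pi G$.

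By accessibility the flows generate a transitive pseudogroup. Theorem~\ref{Tstefan} provides finitely many vectors $D\Psi(v(\Psi^{-1}z))$ that span $T_zM$. They still span if we move $z$ slightly and keep the maps $\Psi$ fixed. Since $\pi G$ is open and dense, we can do this so that $z$ and all intermediate points of all these compositions lie in $\pi G$. Then all the vectors belong to $\widetilde\CD(z)$. Hence $\widetilde\CD(z)=T_zM$, and $F$ is spanning. \qed

\section{Estimates of Trapped Covectors: Proof of Lemma~\ref{Lkey}}\label{Skey}

\subsection{Lemma~\ref{Lkey} and Its Proof}

\begin{lemma}\label{Lkey}
Let $F$ be accessible and spanning. There are $c,L,C>0$ and, for each $N\ge1$, a function $\Omega_N:X\to[0,1]$ with $\|\Omega_N\|_\theta\le Ce^{LN}$, such that:
\begin{enumerate}
\item for every $x\in X$,
\[
\int_{W^u_1(x)}(1-\Omega_N)\circ f^N\,d\vol\le Ce^{-cN};
\]
\item for every box, every $p$ and every $\xi\in\RR^k\setminus\{0\}$,
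\[
m_p\big\{y:\ \Omega_N(p,y)>0,\ \ |\xi|^u_{(p,y)}<e^{-LN}|\xi|\big\}\le Ce^{-cN}.
\]
\end{enumerate}
\end{lemma}

Let $X^*$ be the bundle of rays in $\CN^*$, and define $f^*(x,\xi)=(f^{-1}x,\xi\circ Df)$. The linear stable holonomy lifts the stable sets to $X^*$, and $f^*$ preserves the lifted family. In a box, the lifted plaques are those on which $\xi$ is constant. We use two expanding systems $(Z,g,W)$:
\[
\text{(u)}\ \ (X,f,W^u),\qquad\qquad\text{(s)}\ \ (X^*,f^*,\text{lifted }W^s).
\]
Functions on $X$ are also regarded as functions on $X^*$. For continuous $a,b:Z\to[0,1]$, write $a\prec b$ if $W_1(z)$ meets $\{b>0\}$ for every $z\in\supp a$.

\begin{proof}[Proof of Lemma~\ref{Lkey}]
Let $U_0=T_0\times Y$ be as in \eqref{span}. Let $U_{i+1}$ be the union of the sets $W^u_1(x)$ for $i$ even, and of the sets $W^s_1(x)$ for $i$ odd, over all $x\in U_i$. These sets are open and increasing, and they cover $X$ by accessibility. So $U_l=X$ for some $l$.

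Starting from $b_l=1$, use compactness to choose Lipschitz functions $b_{l-1},\dots,b_0:X\to[0,1]$ with $\supp b_i\subset U_i$ and $b_{i+1}\prec b_i$. The relation is taken in system (u) for $i$ even and in system (s) for $i$ odd. Finally, define a H\"older function on $X^*$ by
\[
b_{-1}(x,\xi)=\|\xi|_{E^u(x)}\|/\|\xi\| .
\]
Condition \eqref{span} says that no covector over $U_0$ annihilates $E^u$ along a whole lifted plaque. Thus $b_0\prec b_{-1}$ in system (s).

For $-1\le i\le l$ put $S_i=\sum_{j=0}^Nb_i\circ(f^*)^j$. When $i\ge0$ this is the function $\sum_{j=0}^Nb_i\circ f^{-j}$ on $X$, so that $S_i\circ f^N=\sum_{j=0}^Nb_i\circ f^j$. Take $t\in(0,1]$ for which Sublemma~\ref{SLmom} holds for all the pairs $(b_{i+1},b_i)$. Put
\[
\kappa=\frac{t^{l+1}}{2l+2},\qquad Y_i=tS_{i+1}-S_i-\kappa N\qquad(-1\le i<l).
\]
The sublemma and Chebyshev's inequality give two estimates. For even $i$, the set $\{Y_i\circ f^N>0\}$ has measure at most $Ce^{-\kappa N}$ in each $W^u_1$. For odd $i$, including $i=-1$, the set $\{Y_i>0\}$ has measure at most $Ce^{-\kappa N}$ in each lifted $W^s_1$.

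Let $\eta:\RR\to[0,1]$ be Lipschitz, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
\Omega_N=\prod_{i\text{ even}}\eta(Y_i).
\]
Since $f^{-1}$ is Lipschitz, $\|\Omega_N\|_\theta\le Ce^{LN}$ for $L$ large. The first estimate gives (1) with $c=\kappa$.

For (2) we may assume that $N$ is large. By the second estimate we may discard those $y$ at which $Y_i>0$ for some odd $i$. At any remaining point with $\Omega_N>0$, we have $S_i\ge tS_{i+1}-\kappa N-1$ for every $i$. As $S_l\ge N$, it follows that
\[
S_{-1}\ge t^{l+1}N-(l+1)(\kappa N+1)\ge1 .
\]
So $b_{-1}\circ(f^*)^j\ge1/(N+1)$ for some $j\le N$. The bundle $E^u$ is invariant, so one application of $f^*$ changes $b_{-1}$ by at most a bounded factor. Hence $b_{-1}\ge C^{-N}/(N+1)$ at the original point. This gives $|\xi|^u_{(p,y)}\ge e^{-LN}|\xi|$ once $L$ is large enough, and proves (2).
\end{proof}

\subsection{A Sublemma and Its Proof}

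The following estimate is related to the large deviation bounds along unstable leaves in \cite{D04}. It compares two Birkhoff sums directly, so it needs no information about invariant measures.

\begin{sublemma}\label{SLmom}
In system {\rm(u)} or {\rm(s)}, let $a,b:Z\to[0,1]$ be H\"older functions with $a\prec b$. There is $C$ such that, for all sufficiently small $t>0$, all $z_0\in Z$ and all $N$,
\[
\int_{W_1(z_0)}\exp\sum_{j=0}^{N}(ta-b)\circ g^j\,d\vol\le C .
\]
\end{sublemma}

\begin{proof}
The function $z\mapsto\int_{W_1(z)}b\,d\vol$ is lower semicontinuous, and it is positive on the compact set $\supp a$. So there is $\delta>0$ with
\begin{equation}\label{dom}
\delta\,a(z)\le\int_{W_1(z)}b\,d\vol\qquad\text{for all }z\in Z .
\end{equation}
For $t\le1$ we also have
\begin{equation}\label{conv}
e^{ta-b}\le1+2ta-b/2 .
\end{equation}

Suppose first that the leaves are manifolds. Their volume growth is at most exponential. Hence, for a large constant $C_2$, the weight $w_0=e^{-C_2d_W(z_0,\cdot)}$ has uniformly bounded integral over the leaf of $z_0$. Let $w_j$ be the density, on the leaf of $g^jz_0$, of the measure
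\[
g^j_*\Big(w_0\exp\Big[\sum_{i<j}(ta-b)\circ g^i\Big]\,\vol\Big).
\]
The map $g^{-1}$ contracts leaves uniformly. The functions $a$, $b$ and the logarithm of the leafwise Jacobian are H\"older along leaves. Therefore $w_j(z)\le Cw_j(z')$ whenever $z'\in W_1(z)$, with $C$ independent of $j$, of $z_0$ and of $t\le1$.

By \eqref{dom} and Fubini's theorem,
\[
\delta\int aw_j\le\int w_j(z)\int_{W_1(z)}b(z')\,d\vol(z')\,d\vol(z)\le C_3\int bw_j .
\]
If $t\le\delta/(4C_3)$, then \eqref{conv} gives
\[
\int w_{j+1}=\int e^{ta-b}w_j\le\int w_j .
\]
So $\int w_{N+1}\le\int w_0\le C$. Since $w_0\ge e^{-C_2}$ on $W_1(z_0)$, the claim follows.

It remains to treat system (s) in type (E). Partition $W_1(z_0)$ into cylinders according to the first $j$ inverse branches. The map $g^j$ sends each cylinder onto a whole set $W_1$, and it sends the conditional measure to $\vol$. On a cylinder, the weight $w_j=\exp\sum_{i<j}(ta-b)\circ g^i$ varies by a bounded factor. Applying \eqref{dom} on each cylinder gives
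\[
\delta\int w_j\cdot a\circ g^j\le C_3\int w_j\cdot b\circ g^j .
\]
By \eqref{conv}, the integrals $\int w_j$ are again non-increasing for $t\le\delta/(4C_3)$.
\end{proof}

\end{document}
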